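\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathsf I}
\newcommand{\D}{\mathsf D}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\len}{len}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{On the Uncomputability of the Capacity of Compound Channels with States Known at the Transmitter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study compound discrete memoryless channels whose i.i.d. state sequence is known non-causally at the transmitter only. The best general lower bound on their capacity is due to Piantanida and Shamai and to Nair, El Gamal and Chia. We extend it to a sequence of $\ell$-letter bounds that converges to the capacity, and show that the two-letter bound can already exceed the known one by any prescribed amount. Our main result is that no finite version of such a bound is tight: no algorithm approximates the capacity to a given accuracy. This holds for the smallest possible number of components, namely two, even when both are deterministic and the state is uniform. In particular, there is no finite-letter capacity formula with computable cardinality bounds. The proof finds the second-order asymptotics of a state-splitting problem and then applies the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
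\end{abstract}

\section{Introduction}

Gel'fand and Pinsker \cite{GP} gave a single-letter formula for the capacity of a discrete memoryless channel (DMC) whose states are revealed in advance to the encoder. In the compound version of their problem, one code must work for each of $K$ channel laws. Equivalently, one message is multicast to $K$ receivers. General bounds appear in \cite{MDT}, and binary and Gaussian models are treated in \cite{KELW,RS}.

Piantanida and Shamai \cite{PS}, and independently Nair, El Gamal and Chia \cite{NEC}, improved the lower bound of \cite{MDT} by combining superposition and Marton coding. Their rate is optimal for degraded components \cite{PS} and for certain deterministic components \cite{NEC}. To our knowledge it has remained the best general bound. Its optimality for semi-deterministic components is among the questions raised in \cite{PS}.

Two related single-letter bounds were recently shown to be loose, by computer-assisted two-letter examples: Marton's inner bound \cite{HLL} and the Zhang--Berger region \cite{ZB}. Such examples leave room for a better formula. Undecidability results, which can exclude every formula of the usual kind, are known for channels with memory \cite{EP} and for the exact solvability of general network coding problems \cite{Li,KY}.

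Here we prove that the capacity of a memoryless compound channel with two deterministic components cannot even be approximated by an algorithm. It follows that the bound of \cite{PS,NEC} can be arbitrarily far from the capacity, and that the question on semi-deterministic components has a negative answer. The channels and codes are classical. The theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP} enters only as a statement about traces of matrices, which arise as conditional covariances of long codes. Section \ref{sec-results} states the results and Section \ref{sec-proof} proves them, using two bounds on a state-splitting problem that are established in Section \ref{sec-split}.

\section{Problem Statement and Main Results}\label{sec-results}

\subsection{Definitions and Problem Statement}

All channel alphabets are finite and logarithms are natural. A compound channel $\mc W$ consists of a probability distribution (PD) $P_S$ on $\mc S$ and DMCs $W_k(y|x,s)$, $k\in\Theta=\{1,\dots,K\}$. The states are i.i.d. according to $P_S$. The index $k$ is fixed during the transmission and unknown to the encoder. We write $Y_k$ for the output of $W_k$, and $\mc W^\ell$ for the channel formed by $\ell$ uses of $\mc W$.

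\begin{definition}[Code and capacity]
A code of length $n$ has an encoder that maps a message and a sequence in $\mc S^n$ into $\mc X^n$, and a decoder that maps $\mc Y^n$ to messages. The capacity $C(\mc W)$ is the supremum of the rates at which the error probability, averaged over the states and maximized over $k$ and the messages, can be made to vanish.
\end{definition}

As usual, $C$ is unchanged if the error is averaged over the messages or if the decoder is told $k$.

\begin{definition}[Deterministic pair]
A \emph{deterministic pair} is a compound channel with $K=2$, uniform $P_S$, and $Y_k=f_k(X,S)$. It is specified by the two finite tables $f_1,f_2$.
\end{definition}

\subsection{Lower Bounds on the Capacity}

Fix $\ell\ge1$ and a PD $P_{X^\ell UV_1\dots V_K|S^\ell}$ with finite auxiliary alphabets, and let $Y_k^\ell$ be the output of $W_k$ on $(X^\ell,S^\ell)$. Let $\bar Y_k$ have the time-averaged PD $\frac1\ell\sum_iP_{Y_{k,i}}$. For $k\in\Theta$ and $\mc K\subseteq\Theta$ put
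\begin{align*}
\Psi_k&=H(\bar Y_k)-\tfrac1\ell\big[H(Y_k^\ell|U,V_k)+I(U,V_k;S^\ell)\big],\\
\Xi_{\mc K}&=\tfrac1\ell\Big[\sum_{k\in\mc K}H(V_k|U,S^\ell)-H(V_{\mc K}|U,S^\ell)\Big].
\end{align*}
Taking the supremum over all such PDs, define
\begin{equation}\label{eq-R}
R_\ell(\mc W)=\sup\min_{\emptyset\ne\mc K\subseteq\Theta}\frac1{|\mc K|}\Big[\sum_{k\in\mc K}\Psi_k-\Xi_{\mc K}\Big].
\end{equation}
For $\ell=1$ we have $\Psi_k=I(U,V_k;Y_k)-I(U,V_k;S)$, and \eqref{eq-R} is the known rate.

\begin{theorem}[\cite{PS,NEC}]\label{thm-old}
Every compound channel satisfies $C\ge R_1$.
\end{theorem}

Interleaving extends this to every $\ell$.

\begin{theorem}\label{thm-new}
Every compound channel satisfies
\[
\tfrac1\ell R_1(\mc W^\ell)\le R_\ell(\mc W)\le C(\mc W),
\]
and both lower bounds tend to $C(\mc W)$ as $\ell\to\infty$.
\end{theorem}

\begin{remark}
The rate $R_\ell$ gives each receiver the full output entropy $H(\bar Y_k)$, however dependent the $\ell$ letters are. Theorem \ref{thm-new} follows easily from Theorem \ref{thm-old}. The substance lies in the next subsection, which shows that the improvement is strict and that the limit cannot be removed.
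\end{remark}

\subsection{Capacity of Channels with Two Deterministic Components}

\begin{theorem}[Uncomputability]\label{thm-main}
There is an algorithm that maps each Turing machine to a deterministic pair $\mc W$ and rationals $\alpha<\alpha'$ such that
\[
C(\mc W)\ge\alpha'\ \text{ if the machine halts},\qquad C(\mc W)\le\alpha\ \text{ otherwise}.
\]
Hence no algorithm, given a deterministic pair and a rational $\epsilon>0$, computes its capacity to within $\epsilon$.
\end{theorem}

Repeating a component gives the same conclusion for every $K\ge2$, whereas for $K=1$ the capacity is computable by \cite{GP}. The theorem excludes every capacity formula that can be evaluated to a prescribed accuracy. This includes finite max--min expressions in information quantities whose auxiliaries have computable cardinality bounds.

\begin{corollary}[Unbounded gains]\label{cor}
Over the class of deterministic pairs, $C-R_\ell$ is unbounded for each fixed $\ell$, and $R_2-R_1$ is unbounded.
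\end{corollary}

\begin{IEEEproof}
We first show that $R_\ell$ is computable on this class. Omitting the superscript $\ell$, the bracket in \eqref{eq-R} equals
\[
\sum_{k\in\mc K}H(\bar Y_k)-\frac1\ell\Big[|\mc K|I(U;S)+\sum_{k\in\mc K}H(V_k,Y_k|U)-H(V_{\mc K}|U,S)\Big].
\]
Since $H(V_{\mc K}|U,S)\le H(Y_{\mc K}|U,S)+\sum_{k\in\mc K}H(V_k|U,Y_k)$, the choice $V_k=Y_k$ is optimal for all $\mc K$ at once. Carath\'eodory's theorem then allows $|\mc U|\le(|\mc X||\mc S|)^\ell+3$, so a grid search approximates $R_\ell$.

If $C\le R_\ell+c$ held throughout the class, then $R_\ell(\mc W^b)/b$ would approximate $C(\mc W)$ within $c/b$ for every $b$. This contradicts Theorem \ref{thm-main}. If $R_2\le R_1+c$ held throughout, Theorem \ref{thm-new} would give $R_1(\mc W^{2b})/(2b)\le R_1(\mc W^b)/b+c/b$. Summing over $b=1,2,4,\dots$ yields $C\le R_1+2c$, which was just excluded.
\end{IEEEproof}

\section{Proof of Theorems \ref{thm-new} and \ref{thm-main}}\label{sec-proof}

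\emph{Notation:} A sequence of $n$ letters from $\mathbb R^m$ is a vector in $\mathbb R^m\otimes\mathbb R^n$, on which $m\times m$ matrices act letter by letter. We normalize by $n$:
\[
\langle x,y\rangle=x^Ty/n,\qquad |x|^2=\langle x,x\rangle,\qquad \tau=\operatorname{tr}/n,\qquad \I(\cdot\,;\cdot)=I(\cdot\,;\cdot)/n.
\]
For matrices, $\|B\|_2^2=\tau(B^TB)$, $\|B\|_1=\tau((B^TB)^{1/2})$, and $\|B\|$ is the operator norm. Scalar functions, such as $x_+=\max(x,0)$, act on symmetric matrices through their eigenvalues.

\subsection{Proof of Theorem \ref{thm-new}}

The first inequality follows from $H(Y_k^\ell)\le\ell H(\bar Y_k)$. For the second, take $b\ell$ channel uses and a uniform permutation $\pi$ of them, independent of the states. Use $\pi$ to form $b$ ordered blocks of length $\ell$, and apply the given PD independently in each block. Now apply Theorem \ref{thm-old} to $\mc W^{b\ell}$ with auxiliaries $(\pi,U^b)$ and $V_k^b$.

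Every term other than the output entropy is $b$ times its value for one block. The output $Y_k^{b\ell}$ is uniform given its type, and its type converges in probability to $P_{\bar Y_k}$. Thus $H(Y_k^{b\ell})/(b\ell)\to H(\bar Y_k)$ as $b\to\infty$, which proves $R_\ell\le C$.

Finally, take a good code of length $\ell$, let $U$ be its uniform message and let the $V_k$ be constant. Fano's inequality gives $\liminf_\ell R_1(\mc W^\ell)/\ell\ge C$. \hfill$\blacksquare$

\subsection{An Uncomputable Matrix Problem}

Let $M,\Lambda$ be real $m\times m$ matrices with $M+M^T\succeq2I$ and $\Lambda=\Lambda^T$. For $mn\times mn$ matrices $0\preceq A\preceq I$ define
\begin{equation}\label{eq-g}
g(A)=\tau\big(M^TAM(I-A)\big)+\tau(\Lambda A),\qquad g^*=\sup_{n,A}g(A).
\end{equation}

\begin{lemma}\label{lem-matrix}
From a Turing machine one can compute such $M,\Lambda$, with algebraic entries, and rationals $g_1<g_2$, such that $g^*\ge g_2$ if the machine halts and $g^*\le g_1$ otherwise.
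\end{lemma}

\begin{IEEEproof}
We use the following form of $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}; see \cite[Sec.~3]{GH} for its formulation by traces. From a machine one can compute finite sets $\mc Q,\mc A$ and a set $\mc N\subseteq(\mc Q\times\mc A)^2$ with the properties below. A \emph{strategy} is a family of $n\times n$ matrices $P_{x,a}\succeq0$, for any $n$, with $\sum_{a\in\mc A}P_{x,a}=I$ for each $x\in\mc Q$. Its \emph{loss} is $\sum_{(u,w)\in\mc N}\tau(P_uP_w)$.
\begin{itemize}
\item If the machine halts, there are strategies consisting of projections with arbitrarily small loss.
\item Otherwise, every strategy has loss at least $1/2$.
\end{itemize}
Here $\mc N$ lists the losing answers to the question pairs of positive probability in the game of \cite{MIP}, so the loss dominates the losing probability on a maximally entangled state. Real matrices suffice, by doubling $n$.

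\emph{Removing the constraints:} This step is a variant of the game-graph reduction of \cite{MRV,MSSV}. For arbitrary projections $P_{x,a}$, let $T_x=\sum_aP_{x,a}$ and
\[
F(P)=\sum_x\|I-T_x\|_2^2+\sum_{(u,w)\in\mc N}\tau(P_uP_w).
\]
Suppose that $F(P)\le\gamma:=(10|\mc N|+10)^{-2}$. The matrix $Z_x=\max(T_x,1)^{-1/2}$ satisfies $\|I-Z_x\|_2\le\sqrt\gamma/2$. Replace each $P_{x,a}$ by $Z_xP_{x,a}Z_x$, and for each $x$ add $(I-T_x)_+$ to one of these. The result is a strategy, and each matrix has moved by at most $2\sqrt\gamma$ in $\|\cdot\|_2$. Its loss is at most $\gamma+4|\mc N|\sqrt\gamma<1/2$, so the machine halts.

Number the elements of $\mc Q\times\mc A$ as $1,\dots,q$. Using $P_u^2=P_u$, write
\begin{equation}\label{eq-affine}
|\mc Q|-F(P)=\sum_uc_u\tau(P_u)-\sum_{u\ne w}h_{uw}^2\tau(P_uP_w),
\end{equation}
where $(h_{uw})$ is real and symmetric with zero diagonal. Let $\nu$ be the supremum of \eqref{eq-affine}. Then $\nu=|\mc Q|$ if the machine halts, and $\nu\le|\mc Q|-\gamma$ otherwise. The right side is affine in each $P_u$, so its supremum over all $0\preceq P_u\preceq I$ is also $\nu$.

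\emph{Passing to one matrix:} Put $m=2q$ and
\[
\Pi=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad H=(h_{uw})\otimes\Pi,\qquad N=\diag(1,\dots,q)\otimes\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Choose integers $c\ge\|H\|+1$ and $\lambda\ge c^2m^2/\sqrt\gamma$, and set
\[
M=\lambda N+cI+H,\qquad \Lambda=\diag(c_u)\otimes\Pi+\lambda^2N^TN+c^2I+2cH-MM^T.
\]
Given $A$, let $B=A-A^2\succeq0$ and $\eta=\|NA+AN-N\|_2$. Expansion gives
\[
\tau(N^TANA)=\tau(N^TNA)-\tfrac12\tau(N^TN)+\tfrac12\eta^2+\tau(N^TNB).
\]
The cross terms between $N$ and $cI+H$ in $\tau(M^TAMA)$ vanish by antisymmetry. Hence, with $g_0=\lambda^2\sum_uu^2$,
\begin{equation}\label{eq-gexp}
g(A)=g_0+\sum_uc_u\tau(A_u)-\tau(HAHA)-\tfrac12\lambda^2\eta^2-\tau\big((\lambda^2N^TN-c^2I-2cH)B\big),
\end{equation}
where $A_u$ is the $n\times n$ diagonal block of $A$ with index $(u,1)$. For projections $P_u$, the choice $A=\bigoplus_u\diag(P_u,I-P_u)$ has $B=0$ and $\eta=0$. Thus $g^*\ge g_0+\nu$.

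For general $A$, the last trace in \eqref{eq-gexp} is nonnegative because $\lambda\ge2c$. Let $A^\circ$ retain only the $q$ diagonal blocks of $A$ of size $2n$. We have $N^2=-\diag(u^2)\otimes I$ and the commutator identity $[N^2,A]=[N,NA+AN-N]$. These give $\|A-A^\circ\|_2\le q\eta$, and so
\[
\tau(HAHA)\ge\tau(HA^\circ HA^\circ)-c^2m^2\eta=\sum_{u\ne w}h_{uw}^2\tau(A_uA_w)-c^2m^2\eta.
\]
Therefore $g(A)\le g_0+\nu+c^2m^2\eta-\lambda^2\eta^2/2\le g_0+\nu+\gamma/2$. Take $g_2=g_0+|\mc Q|$ and $g_1=g_2-\gamma/2$.
\end{IEEEproof}

\subsection{From State Splitting to a Compound Channel}

Let $1/\delta$ be a positive integer, and let $P_\delta$ be the PD of $\delta/2$ times a sum of $4/\delta^2$ independent uniform signs. It has mean zero, variance one and support $\mc A_\delta=\delta\mathbb Z\cap[-2/\delta,2/\delta]$. A \emph{splitting} of length $n$ is a pair of random vectors $(J,J')$ with
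\[
J\in\mc A_\delta^{mn},\qquad S:=J+J'\sim P_\delta^{\otimes mn}.
\]
For rational $\kappa>0$ define
\begin{equation}\label{eq-L}
\mc L(J,J')=\kappa\,\E\langle J,MJ'\rangle+\tfrac12\kappa^2\,\E\langle J,\Lambda J\rangle-\I(J;J').
\end{equation}
Let $\mc V(\kappa,\delta)$ be the supremum of $\mc L$ over all splittings of all lengths. This is a problem of broadcast coordination type, in the sense of \cite{CPC}. We convert it into a capacity by paying the encoder in noiseless bits. A related use of extra outputs appears in \cite{HLL}.

\begin{lemma}\label{lem-channel}
From $(M,\Lambda,\kappa,\delta)$ one can compute integers $c_1,c_2$ and, for each $d\ge1$, a deterministic pair $\mc W_d$ such that
\[
\big|2C(\mc W_d)-d\big(\mc V(\kappa,\delta)-H_0+10c_1\log2\big)\big|\le c_2\log(d+1),\qquad H_0=mH(P_\delta).
\]
\end{lemma}

\begin{IEEEproof}
Implied constants in this proof are computable and independent of $d$. Let $\mc B=(\delta\mathbb Z\cap[-4/\delta,4/\delta])^m$. Let $p$ be the PD on $\mc B^d$ that picks a type uniformly and then a sequence uniformly within that type. Every random $G\in\mc B^d$ satisfies $H(G)\le-\E\log p(G)$. If $G$ is exchangeable, then also
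\begin{equation}\label{eq-exch}
H(G)\ge-\E\log p(G)-|\mc B|\log(d+1).
\end{equation}
For $j,j'\in\mc B^d$ put
\[
\phi(j,j')=\log p(j)+\log p(j')+\sum_{i=1}^d\big(\kappa j_i^TMj_i'+\tfrac12\kappa^2j_i^T\Lambda j_i\big).
\]
Choose $c_1\ge\log_2|\mc B|+2$ with $|\phi|\le c_1d\log2$ for all $d$. Compute integers $b(j,j')$ with
\[
0\le10c_1d+\phi(j,j')/\log2-b(j,j')\le2.
\]
Then $8c_1d\le b\le11c_1d$.

\emph{Channel:} The state consists of $4md/\delta^2$ uniform signs, whose scaled sums form a vector $s\sim P_\delta^{\otimes md}$. The input is $(j,w_1,w_2)$, where $j\in\mc A_\delta^{md}$ and the $w_k$ are binary strings of length at most $11c_1d$. With $j'=s-j$, the outputs are
\[
Y_1=(j,w_1),\qquad Y_2=(j',w_2),
\]
except that both strings are replaced by the empty string if $\len w_1+\len w_2>b(j,j')$.

\emph{Converse:} Consider a code of length $n$ with uniform message $U$. In each channel use,
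\[
H(Y_1)+H(Y_2)\le\E\big[b(j,j')\log2-\log p(j)-\log p(j')\big]+2\log(11c_1d+1).
\]
Let $J,J'$ collect the first parts of all outputs. Given any message, they form a splitting of length $nd$, and
\[
H(Y_1^n|U)+H(Y_2^n|U)\ge H(J|U)+H(J'|U)\ge ndH_0+I(J;J'|U).
\]
By the definition of $b$, it follows that
\[
\tfrac1n\big[I(U;Y_1^n)+I(U;Y_2^n)\big]\le d(\mc V-H_0+10c_1\log2)+O(\log(d+1)).
\]
Fano's inequality gives the upper bound on $2C$.

\emph{Achievability:} Fix a splitting of length $n$ with value $\mc L$, and use Theorem \ref{thm-new} with $\ell=n$. Let $U$ be a uniform permutation of the $nd$ letters, independent of the states. It groups them into $d$ ordered blocks of length $n$. In each block draw $J$ from the conditional PD of the splitting given $S$. Fix an integer $0\le l\le8c_1d$. In each channel use, let $w_1,w_2$ be fresh uniform strings of lengths $b(j,j')-l$ and $l$. Put $V_k=Y_k^n$. Writing $S^n$ for the channel states,
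\[
\Psi_1+\Psi_2-\Xi_{\{1,2\}}=H(\bar Y_1)+H(\bar Y_2)-\tfrac1n\big[I(Y_1^n;Y_2^n|U)+I(Y_1^n,Y_2^n;S^n|U)\big].
\]
The first information term is at most $nd\,\I(J;J')+n\log(11c_1d+1)$, and the second is at most $ndH_0$. The first parts of $\bar Y_1$ and $\bar Y_2$ are exchangeable, so \eqref{eq-exch} gives
\[
\Psi_1+\Psi_2-\Xi_{\{1,2\}}\ge d(\mc L-H_0+10c_1\log2)-O(\log(d+1)).
\]
It remains to balance the receivers. With the expectation also averaged over time,
\[
\E\len w_k\le\Psi_k/\log2\le c_1d+1+\max\len w_k.
\]
So $\Psi_1-\Psi_2$ is positive at $l=0$ and negative at $l=8c_1d$. It drops by $2\log2$ when $l$ grows by one. For some $l$, therefore, $2\min_k\Psi_k\ge\Psi_1+\Psi_2-\log2$. All three terms of \eqref{eq-R} then satisfy the required lower bound. Take the supremum over splittings.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{thm-main}}

Compute $M,\Lambda,g_1,g_2$ by Lemma \ref{lem-matrix}. By Lemmas \ref{lem-lower} and \ref{lem-upper} below, we can compute $\kappa,\delta$ such that
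\[
|2\mc V(\kappa,\delta)/\kappa^2-g^*|\le(g_2-g_1)/4.
\]
The halting and non-halting cases then give bounds on $\mc V$ that are $\kappa^2(g_2-g_1)/4$ apart. Choose $d$ with $d\kappa^2(g_2-g_1)>8c_2\log(d+1)$. Lemma \ref{lem-channel} gives a computable lower bound on $C(\mc W_d)$ in the halting case that strictly exceeds a computable upper bound in the other case. Pick rationals $\alpha<\alpha'$ between them. \hfill$\blacksquare$

\section{The State-Splitting Problem}\label{sec-split}

We now show that $\mc V$ is asymptotic to $\kappa^2g^*/2$, with an effective error term. In this section, the constants in $O(\cdot)$ and the meaning of ``large'' are computable from bounds on $m,\|M\|,\|\Lambda\|$. They never depend on $n$. For a large integer $T$, set
\[
r_0=2^{-2T^2},\qquad r_{k+1}=r_k^4,\qquad \kappa=r_T^2,\qquad \delta=\kappa^4.
\]

\subsection{Lower and Upper Bounds}

\begin{lemma}[Lower bound]\label{lem-lower}
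$\mc V(\kappa,\delta)\ge\frac12\kappa^2\big(g^*-O(\kappa)\big)$.
\end{lemma}

\begin{lemma}[Upper bound]\label{lem-upper}
$\mc V(\kappa,\delta)\le\frac12\kappa^2\big(g^*+O(T^{-1/2})\big)$.
\end{lemma}

The lower bound comes from Gaussian splittings. The upper bound must cover arbitrary nonlinear ones. It conditions on an artificial noisy observation, as in Ozarow's converse \cite{Oz}, and follows the conditional covariances by stochastic localization \cite{El,EM}. The main difficulty is that a few large eigenvalues could dominate the quadratic term in \eqref{eq-g}. Steps 3 and 4 of the proof find a scale at which this does not happen.

\subsection{Proof of Lemma \ref{lem-lower}}

Choose $n$ and $A$ with $\kappa I\preceq A\preceq(1-\kappa)I$ and $g(A)\ge g^*-O(\kappa)$. Take centered jointly Gaussian vectors with covariances $A$ and $I-A$ and cross-covariance $E=\kappa AM(I-A)$. Their canonical correlations are the singular values of $\kappa A^{1/2}M(I-A)^{1/2}$, so their joint law exists and is nondegenerate. Multiply both vectors by $(I+E+E^T)^{-1/2}$ to obtain $G,G'$ with $G+G'$ standard Gaussian. With $\chi=\tau(M^TAM(I-A))$,
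\[
\I(G;G')=\tfrac12\kappa^2\chi+O(\kappa^4),\quad \E\langle G,MG'\rangle=\kappa\chi+O(\kappa^2),\quad \E\langle G,\Lambda G\rangle=\tau(\Lambda A)+O(\kappa).
\]
Hence $\mc L(G,G')=\frac12\kappa^2(g(A)+O(\kappa))$. The covariances of $G$ and $G'$ have spectrum in $[\kappa/2,2]$.

To discretize, write $G=\Gamma(G+G')+\xi$ with $\xi$ Gaussian and independent of $G+G'$. Let $S\sim P_\delta^{\otimes mn}$ be independent of $\xi$, and put $\tilde G=\Gamma S+\xi$. Then $(\tilde G,S-\tilde G)$ has the same second moments as $(G,G')$. Round the coordinates of $\tilde G$ to $\delta\mathbb Z$ to get $\hat G$. Replace those outside $\mc A_\delta$ by zero to get $J$, and let $J'=S-J$.

Each coordinate of $\tilde G$ is sub-Gaussian with variance parameter at most $2$. So the integer-valued coordinates of $(\hat G-J)/\delta$ have second moment $O(\delta^2)$, and hence entropy $O(\delta)$. In particular $\E|J-\tilde G|^2=O(\delta^2)$, and the expectations in \eqref{eq-L} change by $O(\delta)$. Writing $h$ for differential entropy and $L=mn\log(1/\delta)$, we have
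\begin{align*}
H(J)&\le h(G)+L+O(n\delta/\kappa),& H(J')&\le h(G')+L+O(n\delta/\kappa),\\
H(S)&\ge h(G+G')+L-O(n\delta),& H(J|S)&\ge h(\xi)+L-O(n\delta).
\end{align*}
For the first line, add noise uniform on a lattice cell, and bound the differential entropy by the cross-entropy with the density of $G$ or $G'$. The bound on $H(S)$ is the usual Stirling estimate for the binomial entropy. The last bound follows from $H(\hat G|S)\ge h(\xi)+L$ and $H(\hat G-J)=O(n\delta)$.

Since $I(J;J')=H(J)+H(J')-H(S)-H(J|S)$ and $h(G,G')=h(G+G')+h(\xi)$, we get $\I(J;J')\le\I(G;G')+O(\delta/\kappa)$. As $\delta/\kappa=\kappa^3$, the lemma follows. \hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem-upper}}

\emph{Step 1: A penalized maximizer.} Fix $n$. For an arbitrary PD of $(J,S)$ on $\mc A_\delta^{mn}\times\mc A_\delta^{mn}$, put $J'=S-J$, $\omega=(J,J')$, $a=\E J$, $b=\E J'$ and $\D=\frac1nD(P_S\|P_\delta^{\otimes mn})$. With $\beta=2\|M\|^2+2$, let
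\[
\mc F=\mc L(J,J')+\tfrac\kappa8\big(|a|^2+|b|^2\big)-\beta\kappa\D.
\]
From now on the PD is a maximizer of $\mc F$, which exists by compactness. Its value dominates $\mc L$ for every splitting of length $n$, so it suffices to bound $\mc F$. The splitting $J=0$ shows that $\mc F\ge0$.

Since $\langle x,Mx\rangle\ge|x|^2$ and $|y|^2\le2|x|^2+2|x+y|^2$, all vectors satisfy
\begin{equation}\label{eq-quad}
\langle x,My\rangle+\tfrac18(|x|^2+|y|^2)\le-\tfrac18|x|^2+\tfrac{\beta-1}4|x+y|^2.
\end{equation}
A variable $\zeta\sim P_\delta$ has $\E e^{t\zeta}\le e^{t^2/2}$, $\E e^{\zeta^2/4}\le\sqrt2$, and $\E e^{-t\zeta^2}\le e^{-t+3t^2/2}$ for $t>0$. The variational formula for divergence therefore gives, for every PD,
\begin{equation}\label{eq-DV}
|\E S|^2\le2\D,\qquad m-\D/t-\tfrac32mt\le\E|S|^2\le4\D+2m.
\end{equation}
Apply \eqref{eq-quad} to $(J,J')$. Once $\kappa\|\Lambda\|\le1/8$, we get $0\le\mc F/\kappa\le-\frac1{16}\E|J|^2-\D+O(1)$. Thus $\E|J|^2$ and $\E|J'|^2$ are $O(1)$.

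Now condition on a variable $V$ generated from $J$ alone, and average $\mc F$ over $V$. The expectations in $\mc L$ do not change, $\I(J;J')$ does not increase, and $\D$ increases by $\I(V;S)\le\I(V;J)$. Maximality of $\mc F$, and the same argument for $J'$, give
\begin{equation}\label{eq-subg}
\E\big|\E[J|V]-a\big|^2\le8\beta\,\I(V;J),\qquad \E\big|\E[J'|V]-b\big|^2\le8\beta\,\I(V;J').
\end{equation}
Each inequality involves only the joint PD of two variables, so both hold for every $V$.

Let $\rho_0=\E\langle J-a,M(J'-b)\rangle$. Taking $V=J'$ in \eqref{eq-subg} gives $|\rho_0|=O(\I(J;J')^{1/2})$. Applying \eqref{eq-quad} to $(a,b)$ gives
\begin{equation}\label{eq-F}
0\le\mc F\le\kappa\rho_0-\I(J;J')+\tfrac12\kappa^2\E\langle J,\Lambda J\rangle-\tfrac\kappa8|a|^2-\kappa\D.
\end{equation}
Together with \eqref{eq-DV}, these imply
\begin{equation}\label{eq-apriori}
\I(J;J')=O(\kappa^2),\qquad |a|^2+|b|^2+\D=O(\kappa),\qquad \E|S|^2\ge m-O(\sqrt\kappa).
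\end{equation}
Applying \eqref{eq-DV} to conditional PDs also shows that, for every $V$,
\begin{equation}\label{eq-subgS}
\E\big|\E[S|V]\big|^2\le2\,\I(V;S)+O(\kappa).
\end{equation}

\emph{Step 2: Gaussian observations.} Let $Z=J+MJ'$. For $Y\in\{J,J',S,Z\}$ write $Y_t=tY+B_t^Y$, where the $B^Y$ are standard Brownian motions, independent of each other and of $\omega$. Put $\omega_t=(J_t,J'_t)$. We use two standard identities. If $B^Y$ is independent of $(\omega,V)$, and $F,G$ are linear functions of $\omega$, then
\begin{align}
\tfrac d{dt}\I(\omega;Y_t|V)&=\tfrac12\E\,\tau\Cov(Y|V,Y_t),\label{eq-immse}\\
\tfrac d{dt}\E\big\langle\E[F|V,Y_t],\E[G|V,Y_t]\big\rangle&=\E\,\tau\big(\Cov(F,Y|V,Y_t)\Cov(Y,G|V,Y_t)\big).\label{eq-loc}
\end{align}
The first is the I-MMSE relation \cite{GSV}; it shows that $Y_t$ carries normalized information $O(t)$. The second is It\^o's isometry for the filtering equation $d\,\E[F|V,Y_t]=\Cov(F,Y|V,Y_t)\,d\tilde B_t$, where $\tilde B$ is the innovation Brownian motion \cite{El,EM}.

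Let $f(x)=x^2-(x-1)_+^2$, which is convex and $2$-Lipschitz on $[0,\infty)$. Define
\[
\Cov(\omega|V)=\begin{pmatrix}A_V&E_V\\E_V^T&A'_V\end{pmatrix},\quad \Sigma_V=\Cov(S|V),\quad v(V)=\E\big|\E[J|V]\big|^2,\quad \Phi(V)=\E\,\tau f(A_V).
\]
Define $v',\Phi'$ likewise for $J'$. Since \eqref{eq-subg}, \eqref{eq-apriori} and \eqref{eq-subgS} are symmetric in $J,J'$, the estimates below also hold for the primed quantities. Note that $0\le\Phi\le2\E|J|^2=O(1)$. If $B^J$ is independent of $(\omega,V)$, then \eqref{eq-immse} gives
\begin{equation}\label{eq-int}
\tfrac12\int_0^s\big[v(J_\sigma,V)-v(J_\sigma)\big]d\sigma=\I(V;J_s)\le\I(V;J).
\end{equation}
If $V$ is a degraded version of $V'$, then $A_V=\E[A_{V'}|V]+\Cov(\E[J|V']\,|V)$. The function $\tau f$ is convex and $2$-Lipschitz for $\|\cdot\|_1$, so
\begin{equation}\label{eq-mono}
\Phi(V)\le\Phi(V')+2v(V').
\end{equation}

Suppose that $\I(V;\omega)=O(\iota)$, where $\kappa\le\iota\le1$. We claim that, with $S_t$ a fresh observation,
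\begin{align}
v(V)=O(\iota),\qquad \E\|E_V\|_1&=O(\iota^{1/2}),\label{eq-a}\\
\frac1r\int_0^r\E\|\Sigma_{V,S_t}-I\|_2^2\,dt&=O(\iota/r+r)\quad\text{if }\max(\iota,\sqrt\kappa)\le r\le1,\label{eq-b}\\
\E\|\Sigma_V-I\|_1+\E\,\tau(A_V-I)_+&=O(\iota^{1/4}).\label{eq-c}
\end{align}
The bound on $v$ follows from \eqref{eq-subg} and \eqref{eq-apriori}. Likewise $v(V,J')=O(\iota)$, because $\I(V,J';J)\le\I(J';J)+\I(V;\omega)$. For a suitable orthogonal matrix $Q_V$,
\[
\E\|E_V\|_1=\E\big\langle\E[J|V,J'],\,Q_V(J'-\E[J'|V])\big\rangle,
\]
and Cauchy--Schwarz proves \eqref{eq-a}.

Next, \eqref{eq-loc}, \eqref{eq-subgS} and \eqref{eq-immse} give
\[
\int_0^r\E\,\tau(\Sigma_{V,S_t}^2)\,dt\le\E\big|\E[S|V,S_r]\big|^2\le O(\iota)+\int_0^r\E\,\tau(\Sigma_{V,S_t})\,dt=O(r).
\]
By \eqref{eq-apriori}, it follows that $\E\,\tau(\Sigma_{V,S_t})\ge m-O(r)$ for $t\le r$. The identity $\|\Sigma-I\|_2^2=\tau(\Sigma^2-\Sigma)+m-\tau(\Sigma)$ now proves \eqref{eq-b}.

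Finally, take $r=\sqrt\iota$ in \eqref{eq-b}. For $t\le r$, the matrix $\Sigma_V-\E[\Sigma_{V,S_t}|V]$ is positive semidefinite, with expected normalized trace $O(r)$. This bounds the first term of \eqref{eq-c}. The second follows from $A_V\preceq\Sigma_V-E_V-E_V^T$.

\emph{Step 3: Choice of scales.} Put $\Delta(\sigma)=v(J_\sigma,J')-v(J_\sigma)\ge0$. By \eqref{eq-int}, $\int_0^\infty\Delta=O(\kappa^2)$. For $0\le k<T$ consider
\[
\Phi(\omega_{3r_k})-\Phi(\omega_{3r_{k+1}}),\qquad \Phi'(\omega_{3r_k})-\Phi'(\omega_{3r_{k+1}}),\qquad \kappa^{-2}\int_{3r_{k+1}}^{3r_k}\Delta.
\]
Each is at least $-O(r_0)$, by \eqref{eq-mono}, and each has sum $O(1)$ over $k$. So for some $r=r_k$,
\begin{equation}\label{eq-scale}
\Phi(\omega_{3r})\le\Phi(\omega_{3r^4})+O(1/T),\qquad \int_{3r^4}^{3r}\Delta=O(\kappa^2/T),
\end{equation}
and the first bound also holds for $\Phi'$. Note that $\kappa\le r^8$ and $r^{1/4}\le1/T$.

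Now let $s$ range over the $T^2$ values $2^ir^2$, $0\le i<T^2$. These satisfy $r^2\le s$ and $2s\le r^{3/2}$. The nonnegative quantities $\frac1r\int_0^r[v(J_{2s},S_t)-v(J_s,S_t)]dt$ sum to at most $v(J_r,S_r)=O(r)$. Hence some $s$ satisfies
\begin{equation}\label{eq-s}
\frac1r\int_0^r\big[v(J_{2s},S_t)-v(J_s,S_t)\big]dt=O(r/T^2),
\end{equation}
together with the corresponding bound for $J'$. Fix these $r$ and $s$.

\emph{Step 4: Large eigenvalues are negligible.} We first show that
\begin{equation}\label{eq-key}
v(J_s)/s\le\Phi(\omega_{3r})+O(1/T).
\end{equation}
Condition on $V=(J_\sigma,S_t)$ and drop the subscript $V$. The matrix $\Gamma=\Cov(J,S|V)=A+E$ factors as $A^{1/2}Q\Sigma^{1/2}$ with $\|Q\|\le1$. Put $\Gamma_0=A^{1/2}Q$. Then
\begin{align*}
\|\Gamma\|_2^2&\le\|\Gamma_0\|_2^2+\|A\|_2\|\Sigma-I\|_2,\\
\|\Gamma_0\|_2^2&\le\tau f(A)+2\|\Gamma_0-A\|_1+\tau(A-I)_+,\\
\|\Gamma_0-A\|_1&\le\|E\|_1+\tau(A)^{1/2}\|\Sigma-I\|_2.
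\end{align*}
For the middle line, let $x_i$ and $y_i$ be the ordered singular values of $\Gamma_0$ and $A$. Since $x_i^2\le y_i$, we have $x_i^2\le f(x_i)+(y_i-1)_+$. Then use Mirsky's inequality $\frac1n\sum_i|x_i-y_i|\le\|\Gamma_0-A\|_1$ \cite{Mi}.

Let $\Av$ denote the average over $(\sigma,t)\in[s,2s]\times[0,r]$. By \eqref{eq-loc} and \eqref{eq-s}, $\Av\E\|A\|_2^2=O(r/(sT^2))$. By \eqref{eq-b}, $\Av\E\|\Sigma-I\|_2^2=O(s/r)$. Therefore $\Av\E[\|A\|_2\|\Sigma-I\|_2]=O(1/T)$. The other error terms have average $O(r^{1/4})$, by \eqref{eq-a}, \eqref{eq-c} and $s/r\le r^{1/2}$.

As a Gaussian observation of $\omega$, the pair $(J_\sigma,S_t)$ has precision matrix at most $(\sigma+2t)I\preceq3rI$. It is thus a degraded version of $\omega_{3r}$, and \eqref{eq-mono} gives $\Av\E\|\Gamma\|_2^2\le\Phi(\omega_{3r})+O(1/T)$. On the other hand, for $\sigma\in[s,2s]$, identity \eqref{eq-loc} gives
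\[
\int_0^r\E\|\Gamma\|_2^2\,dt=v(J_\sigma,S_r)-v(J_\sigma)\ge v(J_s,S_r)-O(s).
\]
Consequently
\begin{equation}\label{eq-mixed}
v(J_s,S_r)/r\le\Phi(\omega_{3r})+O(1/T).
\end{equation}
When $S\sim P_\delta^{\otimes mn}$, the vector $S_r$ is sub-Gaussian with variance parameter $r+r^2$. The actual PD of $S_r$ has normalized divergence at most $\D$ from that reference. Arguing as for \eqref{eq-subgS}, and then using \eqref{eq-int}, we obtain
\[
r^2\,\E\big|\E[S|J_s]\big|^2\le2(r+r^2)\big(\I(J_s;S_r)+\D\big)\le(r+r^2)\big(s\,v(J_s,S_r)+O(\kappa)\big).
\]
Also $\E|\E[J'|J_s]|^2=O(\kappa)$, by \eqref{eq-subg} and $\I(J_s;J')\le\I(J;J')$. So $v(J_s)\le\E|\E[S|J_s]|^2+O(\sqrt\kappa)$. With \eqref{eq-mixed}, $\kappa\le r^8$ and $s\ge r^2$, this proves \eqref{eq-key}.

For the rest of the proof, the matrices are conditional on $(\omega_\sigma,Z_\theta)$, where $0\le\theta\le\kappa$. Put $u=(1-r)s$, and let $\Av$ now denote the average over $\sigma\in[3r^4,u]$, an interval of length $s(1-O(r))$. All bounds are uniform in $\theta$.

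The variable $V=(J',Z_\theta)$ has $\I(V;J)=O(\kappa)$. Restricting the integral \eqref{eq-int} to $[u,s]$ gives $rs\,[v(J_u,V)-v(J_s)]\le O(\kappa)$. By \eqref{eq-loc}, applied to the observation of $\omega$,
\[
\int_0^u\E\|A\|_2^2\,d\sigma\le v(\omega_u,Z_\theta)\le v(J_u,V)\le v(J_s)+O(\kappa/(rs)).
\]
Thus \eqref{eq-key} gives $\Av\E\|A\|_2^2\le\Phi(\omega_{3r})+O(1/T)$. However, \eqref{eq-mono} and \eqref{eq-scale} give $\E\,\tau f(A)\ge\Phi(\omega_{3r})-O(1/T)$ throughout $[3r^4,u]$. Subtracting, and repeating the argument for $J'$, we find
\begin{equation}\label{eq-spike}
\Av\E\big[\|(A-I)_+\|_2^2+\|(A'-I)_+\|_2^2\big]=O(1/T).
\end{equation}

Let $\hat A=\min(A,1)$ and $\Omega=\Cov(\omega|\omega_\sigma,Z_\theta)-\diag(\hat A,I-\hat A)$. Since $\Sigma=A+A'+E+E^T$, the bounds \eqref{eq-a} and \eqref{eq-c} give $\E\|\Omega\|_1=O(r^{1/4})$. Moreover $-I\preceq\Omega\preceq2\diag(A,A')$, and $x^2\le4|x|+4(x-2)_+^2$ for $x\ge-1$. Applying this to the eigenvalues of $\Omega$ and using \eqref{eq-spike} yields
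\begin{equation}\label{eq-Omega}
\Av\E\|\Omega\|_2^2=O(1/T).
\end{equation}

\emph{Step 5: The cost of correlation.} Let $\rho(\sigma,\theta)=\E\,\tau\Cov(J,MJ'|\omega_\sigma,Z_\theta)$. We first compare $\rho(\sigma,0)$ with $\rho_0$. Put $(a_1,b_1)=\E[\omega|J_\sigma]$ and $(a_2,b_2)=\E[\omega|\omega_\sigma]$. Then
\[
\rho_0-\rho(\sigma,0)=\E\langle a_2-a_1,M(b_2-b)\rangle+\E\langle a_1-a,M(b_1-b)\rangle.
\]
Here $\E|a_2-a_1|^2\le\Delta(\sigma)$. By \eqref{eq-subg}, $\E|b_1-b|^2=O(\kappa^2)$, while $\E|b_2-b|^2$ and $\E|a_1-a|^2$ are $O(\sigma)$. So \eqref{eq-scale} gives
\begin{equation}\label{eq-rho}
\Av|\rho_0-\rho(\sigma,0)|=O\big(\sqrt{s\Av\Delta}+\kappa\sqrt s\big)=O(\kappa T^{-1/2}).
\end{equation}

Conditioning on separate noisy observations of $J$ and $J'$ cannot increase their mutual information. By the chain rule,
\begin{align*}
\I(J;J')&\ge\I(J;J'|\omega_\sigma)-\I(J;J'|\omega_\sigma,Z_\kappa)\\
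&=\I(\omega;Z_\kappa|\omega_\sigma)-\I(\omega;Z_\kappa|\omega_\sigma,J')-\I(\omega;Z_\kappa|\omega_\sigma,J).
\end{align*}
Express the three terms by \eqref{eq-immse}. The second involves the conditional variance of $J$, and the third that of $MJ'$. These variances only increase, on average, when the conditioning on $J'$, respectively $J$, is dropped. Hence
\begin{equation}\label{eq-transport}
\I(J;J')\ge\int_0^\kappa\rho(\sigma,\theta)\,d\theta=\kappa\rho(\sigma,0)+\int_0^\kappa(\kappa-\theta)\,\partial_\theta\rho(\sigma,\theta)\,d\theta.
\end{equation}
By \eqref{eq-loc},
\begin{align*}
-\partial_\theta\rho&=\E\,\tau\big((A+EM^T)(E+MA')M^T\big)\\
&=\E\,\tau\big(M^T\hat AM(I-\hat A)\big)+O\big(\E\|\Omega\|_2+\E\|\Omega\|_2^2\big).
\end{align*}
Also $\E\langle J,\Lambda J\rangle=\E\,\tau(\Lambda\hat A)+O(r^{1/4})$, by \eqref{eq-a} and \eqref{eq-c}. Insert \eqref{eq-transport} into \eqref{eq-F}, average over $\sigma$, and use \eqref{eq-Omega} and \eqref{eq-rho}. Since $0\preceq\hat A\preceq I$, we conclude that
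\[
\mc F\le\int_0^\kappa(\kappa-\theta)\Av\E\,g(\hat A)\,d\theta+O(\kappa^2T^{-1/2})\le\tfrac12\kappa^2\big(g^*+O(T^{-1/2})\big).
\]
This bound is uniform in $n$, which proves the lemma. \hfill$\blacksquare$

\section{Summary and Discussion}

The rate of \cite{PS,NEC} is the first of a sequence of lower bounds $R_\ell$ that converges to the capacity. For two deterministic components, the gain from $R_1$ to $R_2$ is unbounded, and so is the gap from any fixed $R_\ell$ to the capacity. No computable expression closes this gap. Since the $R_\ell$ are computable for these channels, it also follows that no algorithm generates upper bounds that always converge to the capacity.

The channels constructed here have very large alphabets, and Corollary \ref{cor} is proved by contradiction. A small explicit channel with $R_2>R_1$ would therefore still be of interest. Our argument does not address less noisy components or the scalar compound Gaussian dirty-paper channel of \cite{PS}. It is natural to ask whether a similar reduction applies to the two-receiver broadcast channel without states.

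\begin{thebibliography}{99}
\bibitem{GP} S. I. Gel'fand and M. S. Pinsker, ``Coding for channel with random parameters,'' \emph{Probl. Control Inform. Theory}, vol. 9, no. 1, pp. 19--31, 1980.
\bibitem{MDT} P. Mitran, N. Devroye, and V. Tarokh, ``On compound channels with side information at the transmitter,'' \emph{IEEE Trans. Inf. Theory}, vol. 52, 2006.
\bibitem{KELW} A. Khisti, U. Erez, A. Lapidoth, and G. W. Wornell, ``Carbon copying onto dirty paper,'' \emph{IEEE Trans. Inf. Theory}, vol. 53, 2007.
\bibitem{RS} S. Rini and S. Shamai (Shitz), ``On the capacity of the carbon copy onto dirty paper channel,'' arXiv:1707.02398, 2017.
\bibitem{PS} P. Piantanida and S. Shamai (Shitz), ``On the capacity of compound state-dependent channels with states known at the transmitter,'' in \emph{Proc. IEEE ISIT}, 2010; arXiv:1004.4917.
\bibitem{NEC} C. Nair, A. El Gamal, and Y.-K. Chia, ``An achievability scheme for the compound channel with state noncausally available at the encoder,'' arXiv:1004.3427, 2010.
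\bibitem{HLL} M. Huang, Y. Liu, and Y. Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869, 2026.
\bibitem{ZB} ``On the tightness of the Zhang--Berger region for two-description coding,'' arXiv:2612.16425, 2026.
\bibitem{EP} D. Elkouss and D. P\'erez-Garc\'ia, ``Memory effects can make the transmission capability of a communication channel uncomputable,'' \emph{Nature Commun.}, vol. 9, 2018.
\bibitem{Li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' \emph{IEEE Trans. Inf. Theory}, vol. 69, 2023.
\bibitem{KY} L. K\"uhne and G. Yashfe, ``On entropic and almost multilinear representability of matroids,'' arXiv:2206.03465, 2022.
\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383, 2020.
\bibitem{GH} I. Goldbring and B. Hart, ``The universal theory of the hyperfinite II$_1$ factor is not computable,'' arXiv:2006.05629, 2020.
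\bibitem{MRV} L. Man\v{c}inska, D. E. Roberson, and A. Varvitsiotis, ``On deciding the existence of perfect entangled strategies for nonlocal games,'' \emph{Chicago J. Theoret. Comput. Sci.}, 2016.
\bibitem{MSSV} L. Man\v{c}inska, P. Spaas, T. Spirig, and M. Vernooij, ``Gap-preserving reductions and RE-completeness of independent set games,'' arXiv:2505.05253, 2025.
\bibitem{CPC} P. Cuff, H. Permuter, and T. M. Cover, ``Coordination capacity,'' \emph{IEEE Trans. Inf. Theory}, vol. 56, 2010.
\bibitem{Oz} L. Ozarow, ``On a source-coding problem with two channels and three receivers,'' \emph{Bell Syst. Tech. J.}, vol. 59, 1980.
\bibitem{El} R. Eldan, ``Thin shell implies spectral gap up to polylog via a stochastic localization scheme,'' \emph{Geom. Funct. Anal.}, vol. 23, 2013.
\bibitem{EM} A. El Alaoui and A. Montanari, ``An information-theoretic view of stochastic localization,'' \emph{IEEE Trans. Inf. Theory}, vol. 68, 2022.
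\bibitem{GSV} D. Guo, S. Shamai (Shitz), and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.
\bibitem{Mi} L. Mirsky, ``Symmetric gauge functions and unitarily invariant norms,'' \emph{Quart. J. Math.}, vol. 11, 1960.
\end{thebibliography}

\end{document}
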